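\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\Rb}{\overline{R}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}

\begin{document}

\title{On the Galois representations that extend to $\Aut(\widehat{F}_2)$}
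\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14G32; Secondary 20E18, 20F28, 11F80}

\begin{abstract}
Bely\u{\i} embedded $\mathrm{Gal}(\Qb/\Q)$ into $A=\Aut(\widehat F_2)$. Bleher, Chinburg and Lubotzky showed that the Galois action on the adelic Tate module of the generalized Jacobian of a Bely\u{\i} cover extends to an open subgroup of $A$. We prove a converse. A strongly irreducible compatible system extends projectively to an open subgroup of $A$ if and only if it is, up to twist, a tensor construction on their representations. It follows that the system attached to a non-CM newform of weight at least $3$ never extends, and neither does the adelic Tate module of a non-CM elliptic curve. The proof rests on a superrigidity theorem for representations of $\Aut(\widehat F_d)$ in large characteristic. We also show that the $\ell$-adic analogue of this superrigidity is false: for every odd $\ell$, the group $A$ surjects onto a free pro-$\ell$ group of infinite rank.
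\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

Let $A=\Aut(\widehat F_2)$, where $\widehat F_2$ is the free profinite group of rank two. We regard $G_\Q=\mathrm{Gal}(\Qb/\Q)$ as a subgroup of $A$ by Bely\u{\i}'s embedding \cite{Belyi}, so that the Grothendieck--Teichm\"uller group $\widehat{GT}$ lies between $G_\Q$ and $A$. All homomorphisms in this paper are continuous. If $K$ is a number field, we say that a linear or projective representation of $G_K$ \emph{extends} to an open subgroup $U$ of $A$ if some homomorphism from $U$ to the same target agrees with it on an open subgroup of $G_K$.

Motivated by a problem of Lochak and Schneps \cite{LS}, Bleher, Chinburg and Lubotzky proved in \cite[Theorem 1.2]{BCL} that the adelic Tate module of the generalized Jacobian of any Bely\u{\i} cover extends to an open subgroup of $A$. Their method is a profinite form of a construction of Grunewald and Lubotzky \cite{GL}. They asked whether the same holds for ordinary Jacobians, and for the representations attached to modular forms of other weights. In \cite[\S5]{BCL} they studied when their particular extension descends to the Jacobian, but this leaves open whether some other extension exists. The goal of this paper is to take all possible extensions into account. We begin with the answers to these two questions.

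\begin{theorem}
\label{thm:examples}
Let $m$ and $g$ be positive integers.
\begin{enumerate}
\item[i.] Let $f$ be a non-CM newform of weight $k\ge3$. For all large $\ell$, no $\ell$-adic representation attached to $f$ extends, even projectively, to an open subgroup of index at most $m$ in $A$.
\item[ii.] There is an integer $h=h(m)$ with the following property. If $E$ is a non-CM elliptic curve over $\Qb$, then for all large primes $\ell\equiv-1 \bmod h$, the Tate module $T_\ell(E)$ does not extend to an open subgroup of index at most $m$. In particular, the adelic Tate module $T(E)$ extends to no open subgroup of $A$.
\item[iii.] The abelian varieties $B$ of dimension $g$ over $\Qb$ with $\mathrm{End}(B)=\Z$ for which $T(B)$ extends to some open subgroup of $A$ lie in finitely many isogeny classes.
\end{enumerate}
\end{theorem}

Part (ii) conflicts with the proof of the illustrative Theorem 1.1 of \cite{BCL}. We locate the problem in Remark \ref{rem:gap} and give a substitute in Example \ref{ex:positive}. It does not affect the results of \cite{BCL} that we use.

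To state the general result, let $R$ be a characteristic open subgroup of $\widehat F_2$, and put $H=\widehat F_2/R$ and $\Rb=R/[R,R]$. Let $A(R)$ be the group of automorphisms that induce the identity on $H$. The letter $\lambda$ will denote an embedding $\Qb\to\Qb_\ell$, for a varying prime $\ell$. For each irreducible representation $V$ of $H$ over $\Qb$, the group $A(R)$ acts on
$$W_{V,\lambda}=\Hom_H\bigl(V\otimes_\lambda\Qb_\ell,\ \Rb\otimes_{\widehat\Z}\Qb_\ell\bigr).$$
Up to multiplicity, these are the isotypic pieces of the representations in \cite{BCL}. A \emph{Schur system of level $R$} is a family of representations of $A(R)$ of the form
$$\theta_\lambda=\bigotimes_V\mathbb{S}_{\mu_V}(W_{V,\lambda}).$$
Here $\mathbb{S}_{\mu_V}$ is the Schur functor of a possibly empty partition $\mu_V$, which is independent of $\lambda$ and has fewer than $\dim W_{V,\lambda}$ parts.

A \emph{compatible system} is a family $\rho_\lambda:G_K\to\GL_n(\Qb_\ell)$ with the following property. For almost every prime $v$ of $K$ there is a polynomial $P_v$ over $\Qb$ such that, whenever $v\nmid\ell$, the representation $\rho_\lambda$ is unramified at $v$ and Frobenius has characteristic polynomial $\lambda(P_v)$. We call the system \emph{strongly irreducible} if each $\rho_\lambda$ is irreducible on all open subgroups, and if, for each $m$ and all large $\ell$, the reduction of $\rho_\lambda$ is irreducible on all open subgroups of index at most $m$. This holds for non-CM newforms of weight at least $2$ by \cite{Ribet1,Ribet2}, and for abelian varieties with endomorphism ring $\Z$ over $\Qb$ by \cite{Faltings,MW}. We write $\PP\rho_\lambda$ for the projective representation defined by $\rho_\lambda$.

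\begin{theorem}
\label{thm:main1}
For a strongly irreducible compatible system $(\rho_\lambda)$, the following are equivalent.
\begin{enumerate}
\item[a.] There is one open subgroup of $A$ to which every $\PP\rho_\lambda$ extends.
\item[b.] There is an $m$ such that, for infinitely many $\ell$, some $\PP\rho_\lambda$ extends to an open subgroup of index at most $m$.
\item[c.] There is a Schur system $(\theta_\lambda)$ such that each $\rho_\lambda$ is isomorphic, on an open subgroup of $G_K$, to the twist of $\theta_\lambda$ by a character.
\end{enumerate}
\end{theorem}

Thus the sufficient condition supplied by \cite[Theorem 1.2]{BCL} is also necessary, up to linear algebra and twisting. The reason is group theoretic. For a profinite group $G$ and a given prime $\ell$, let $G^+$ be the closed subgroup generated by all pro-$\ell$ subgroups of $G$.

\begin{theorem}
\label{thm:main2}
Let $d\ge2$ and $n\ge1$. There is a characteristic open subgroup $R$ of $\widehat F_d$ such that the following holds for all primes $\ell$ larger than a constant depending on $d$ and $n$. Let $U$ be an open subgroup of index at most $n$ in $\Aut(\widehat F_d)$, and let $\rho$ be a semisimple representation of $U$ of dimension at most $n$ over $\Fb_\ell$. Then $\Aut(\widehat F_d)^+\subset U$, and the restriction of $\rho$ to $\Aut(\widehat F_d)^+$ factors through the action of this group on $\Rb/\ell\Rb$.
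\end{theorem}

We prove this in \S\ref{s:rigid}, using results that depend on the classification of finite simple groups. Theorems \ref{thm:main1} and \ref{thm:examples} are deduced in \S\ref{s:Galois} and \S\ref{s:Jacobians}.

One would expect a stronger statement to lie behind Theorem \ref{thm:main2}, namely that every $\ell$-adic representation of $A$ that is irreducible on all open subgroups is virtually a twist of some $\theta_\lambda$. In \S\ref{s:free} we disprove this.

\begin{theorem}
\label{thm:free}
For every odd prime $\ell$, the automorphism group of the free pro-$\ell$ group of rank two, and hence also $A$, surjects onto a free pro-$\ell$ group of countably infinite rank.
\end{theorem}

In particular, $A$ has continuous families of representations with open image in $\SL_n(\Z_\ell)$, while for a given $\ell$ there are only countably many $\theta_\lambda$ up to isomorphism. The closest earlier result that we know of is Roman'kov's theorem \cite{Romankov} that the automorphism group of a non-abelian free pro-$\ell$ group is not finitely generated.

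Two questions remain open. We do not determine which systems of characters extend, and this is why Theorem \ref{thm:main1} is projective. We also do not decide whether, for one fixed $\ell$ and with no bound on the index, every $\ell$-adic Galois representation extends. Theorem \ref{thm:free} shows that $\ell$-adic superrigidity of $A$ is not available to settle this.

\section{Linear representations of $\Aut(\widehat F_d)$ in large characteristic}
\label{s:rigid}

In this section, $F=\widehat F_d$ for a fixed $d\ge2$, and $A=\Aut(F)$. For an open normal subgroup $N$ of $F$, let $A(N)$ be the group of $\alpha\in A$ with $\alpha(g)\in gN$ for all $g\in F$. By Gasch\"utz's lemma \cite{Ga}, any two surjections from $F$ onto the same group differ by an element of $A$. In particular, automorphisms of quotients of $F$ lift to $F$. We will use the following consequence, which is \cite[Theorem 2.1]{BCL}: if $\widetilde N$ is a characteristic abelian quotient of $N$, then $A(N)$ induces every $F/N$-automorphism of $\widetilde N$ that fixes the extension class in $H^2(F/N,\widetilde N)$.

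We also need three results on finite groups.
\begin{enumerate}
\item[(LP)] (Larsen--Pink \cite[Theorem 0.2]{LP}.) There is a constant $c_1(n)$ such that every finite group $\Gamma\subset\GL_n(\Fb_\ell)$ acting semisimply has normal subgroups $\Gamma_2\subset\Gamma_1$ with these properties: $[\Gamma:\Gamma_1]\le c_1(n)$, the group $\Gamma_1/\Gamma_2$ is a possibly empty product of simple groups of Lie type in characteristic $\ell$, and $\Gamma_2$ is abelian of order prime to $\ell$.
\item[(LM)] (Lucchini--Morini \cite{LM}.) Let $L$ be a finite $d$-generated group with a unique minimal normal subgroup $M$. The proportion of the lifts of a generating $d$-tuple of $L/M$ that generate $L$ tends to $1$ as $|M|\to\infty$.
\item[(GH)] (Guralnick--Hoffman \cite{GH}.) If $V$ is a faithful irreducible module for a finite group $L$, then $\dim H^1(L,V)\le\frac12\dim V$.
\end{enumerate}
By the \emph{$2$-rank} of a finite group we mean the largest rank of an elementary abelian $2$-group occurring as a section. Applying (LP) to Sylow $2$-subgroups shows that, for $\ell\ge5$, finite subgroups of $\GL_n(\Fb_\ell)$ have $2$-rank at most $c_2(n)=n+\lfloor\log_2c_1(n)\rfloor$. In particular, $\Gamma_1/\Gamma_2$ has at most $c_2(n)$ simple factors.

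\begin{lemma}
\label{lem:nonabelian}
If $M$ is a non-abelian chief factor of $F$ whose centralizer $C$ in $F$ has at most $n$ conjugates under $A$, then $|M|$ is bounded in terms of $n$.
\end{lemma}

\begin{proof}
The group $L=F/C$ has $M\cong S^k$ as its unique minimal normal subgroup, where $S$ is simple. By (LM), we may assume that at least $|M|^d/2$ of the lifts of $F\to L/M$ to $L$ are surjective. Their kernels are $A$-conjugate to $C$. Two of these lifts with the same kernel differ by an automorphism of $L$ that is trivial on $L/M$. Such an automorphism is determined by its restriction to $M$. Its image in $\Out(M)=\Out(S)\wr \mathfrak S_k$ centralizes $L/M$, which is transitive on the $k$ factors. So there are at most $k\,|\Out(S)|\,|M|$ such automorphisms, and
$$n\ge \frac{|S|^k}{2k\,|\Out(S)|}.$$
The lemma follows, since $|\Out(S)|=O(\log|S|)$ by the classification.
\end{proof}

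\begin{lemma}
\label{lem:level}
For every $n$ there is a characteristic open subgroup $R$ of $F$ with the following property for all large $\ell$. Every irreducible representation $V$ of $F$ over $\Fb_\ell$ that has dimension at most $n$ and at most $n$ non-isomorphic $A$-conjugates is trivial on $R$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the image of $F$ in the sum of the conjugates of $V$. It is a characteristic quotient of $F$. We apply (LP), with $\ell>c_1(n^2)$. By the Jordan--H\"older theorem, the chief factors of $\Gamma$ of order divisible by $\ell$ are non-abelian and have at most $c_2(n^2)$ different centralizers. These centralizers are permuted by $A$. By Lemma \ref{lem:nonabelian} there is no such chief factor once $\ell$ is large, so $\Gamma_1=\Gamma_2$.

Let $R'$ be the intersection of the open subgroups of index at most $c_1(n^2)$ in $F$, and let $h=[F:R']$. Then $R'$ acts diagonally, through an $A$-stable set of at most $n^2$ characters. If $u\in\widehat\Z^*$ and $u\equiv1\bmod h$, then multiplication by $u$ on $R'/[R',R']$ fixes the extension class, so it is induced by $A(R')$. A character of order $e$ therefore has at least $\varphi(e)/h$ conjugates, where $\varphi$ is Euler's function. Hence the orders of our characters divide an integer $e_0$ independent of $V$ and $\ell$. We take $R=[R',R']\,(R')^{e_0}$.
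\end{proof}

\begin{lemma}
\label{lem:abelian}
Let $M$ be a normal elementary abelian $p$-subgroup of a finite group $G$ that is semisimple as a module for $\overline G=G/M$. Let $\mathcal B$ be the group of automorphisms of $G$ that induce the identity on $\overline G$. For a simple $\F_p[\overline G]$-module $V$, put
$$k_V=\mathrm{End}_{\overline G}(V),\qquad D_V=H^1(G,V)/H^1(\overline G,V).$$
Then $\mathcal B\to\prod_V\GL_{k_V}(D_V)$ is surjective with solvable kernel.
\end{lemma}

\begin{proof}
The restriction map $\mathcal B\to\Aut_{\overline G}(M)=\prod_V\GL(\Hom_{\overline G}(M,V))$ has abelian kernel $Z^1(\overline G,M)$. Its image is the stabilizer of the extension class $\beta$. An element $(\gamma_V)$ fixes $\beta$ exactly when $\tau_V\gamma_V=\tau_V$ for all $V$, where
$$\tau_V:\Hom_{\overline G}(M,V)\to H^2(\overline G,V),\qquad f\mapsto f_*\beta.$$
The group of such $\gamma_V$ maps onto $\GL(\ker\tau_V)$ with abelian kernel, and $\ker\tau_V=D_V$ by the inflation-restriction sequence.
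\end{proof}

\begin{proposition}
\label{prop:simple}
For every $n$ there is a characteristic open subgroup $R$ of $F$ with the following property for all large $\ell$. Let $U$ be an open normal subgroup of index at most $n$ in $A$. Let $\phi:U\to T$ be a surjection onto a simple group of Lie type in characteristic $\ell$ of $2$-rank at most $n$. Then $\phi$ kills every element of $U\cap A(R)$ that acts trivially on $\Rb/\ell\Rb$.
\end{proposition}

\begin{proof}
We assume $\ell>\max(n,7)$. Choose characteristic open subgroups $F=R_0\supset R_1\supset\cdots$ with trivial intersection, and with no characteristic subgroup strictly between consecutive terms. The $A(R_i)$ are normal in $A$ and form a basis of neighborhoods of $1$. So there is an $i$ with $\phi(U\cap A(R_i))=T$ and $\phi(U\cap A(R_{i+1}))=1$. Put
$$G=F/R_{i+1},\quad M=R_i/R_{i+1},\quad \overline G=G/M,\quad \mathcal B=A(R_i)/A(R_{i+1}).$$
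By Gasch\"utz's lemma, $\mathcal B$ is the group of all automorphisms of $G$ inducing the identity on $\overline G$. Since $\ell>n$ and $T=T^+$, the map $\phi$ induces a surjection $\phi:\mathcal B^+\to T$ such that
\begin{equation}
\label{eq:equivariant}
\phi(ubu^{-1})=\phi(u)\phi(b)\phi(u)^{-1}\qquad(u\in U,\ b\in\mathcal B^+).
\end{equation}
The group $M$ is generated by the $A$-conjugates of one minimal normal subgroup of $G$.

Suppose first that $M=M_1\times\dots\times M_s$ with the $M_j$ non-abelian and minimal normal in $G$. Then $G$ is the fiber product over $\overline G$ of the groups $G/\prod_{j'\ne j}M_{j'}$. It follows that $\mathcal B$ is an extension of a product of symmetric groups by $\prod_j\mathcal B_j$, where $\mathcal B_j$ consists of the automorphisms that induce the identity on $G/M_j$. As $M_j$ has trivial center, $\mathcal B_j$ embeds in $\Aut(M_j)$. Since $T$ is not alternating, $\phi$ maps $\mathcal B^+\cap\prod_j\mathcal B_j$, and hence $\prod_j\mathcal B_j^+$, onto $T$. The groups $\phi(\mathcal B_j^+)$ are normal in $T$ and commute with each other, so exactly one of them is non-trivial. By \eqref{eq:equivariant}, $U$ stabilizes the corresponding $M_j$. Lemma \ref{lem:nonabelian} now bounds $|M_j|$. This is impossible for large $\ell$, because $\ell$ divides $|\Aut(M_j)|$.

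So $M$ is a semisimple $\F_p[\overline G]$-module for some prime $p$. By Lemma \ref{lem:abelian}, $\phi$ factors through $\GL(D_V)^+$ for a unique $V$. Then $T\cong\PSL(D_V)$. As $\ell>7$, this forces $p=\ell$, and we may identify $\phi$ with the projection to $\PSL(D_V)$. The diagonal matrices with entries $\pm1$ show that $2\le\dim_{k_V}D_V\le n+2$.

By \eqref{eq:equivariant}, each $u\in U$ preserves the isomorphism class of $V$. So there is an additive bijection $t$ of $V$ with $t(gv)=u(g)t(v)$, and $t$ is semilinear over $k_V$. The map $c\mapsto t\circ c\circ u^{-1}$ on cocycles gives a semilinear automorphism $t_u$ of $D_V$. By \eqref{eq:equivariant}, $t_u$ and $\phi(u)$ induce the same automorphism of $\PSL(D_V)$. The projective semilinear group acts faithfully on $\PSL(D_V)$. Hence $t$ is linear, and $\phi(u)$ is the class of $t_u$. In particular, the irreducible representation $V\otimes_{k_V}\Fb_\ell$ has at most $n$ conjugates under $A$.

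We next bound $\dim_{k_V}V$. Let $N$ be the kernel of the action of $F$ on $V$, and let $L=F/N$. Let $N'$ be the intersection of the kernels of the finitely many $F$-homomorphisms $N\to V$, so that $H^1(F/N',V)=H^1(F,V)$. Lemma \ref{lem:abelian}, applied to $N/N'\subset F/N'$, shows that $A(N)$ induces the full general linear group of $H^1(F,V)/H^1(L,V)$. But $A(N)$ preserves the chain
$$H^1(L,V)\subset H^1(\overline G,V)\subsetneq H^1(G,V)\subset H^1(F,V).$$
Therefore $D_V=H^1(F,V)/H^1(L,V)$. If $V$ is non-trivial, then $\dim H^1(F,V)=(d-1)\dim V$, and (GH) gives $\dim V\le2\dim D_V\le2n+4$.

Let $R$ be the subgroup given by Lemma \ref{lem:level} for $2n+4$. It acts trivially on $V$. For $\ell\nmid[F:R]$ we have $H^1(F,V)=\Hom_F(\Rb/\ell\Rb,V)$. If $u\in U\cap A(R)$ acts trivially on $\Rb/\ell\Rb$, we can take $t=1$, and then $t_u=1$. So $\phi(u)=1$.
\end{proof}

Let $R$ be characteristic and open, let $H=F/R$, and let $\ell>\max(3,|H|,[A:A(R)])$. Then $A^+=A(R)^+$. The group $A(R)$ maps onto $\Aut_H(\Rb/\ell\Rb)$, since the extension class vanishes. So the image of $A^+$ is
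\begin{equation}
\label{eq:S}
\mathcal S=\prod_V\SL_{k_V}\bigl(\Hom_H(V,\Rb/\ell\Rb)\bigr),
\end{equation}
where $V$ runs over the simple $\F_\ell[H]$-modules. Since $\ell\ge5$, the group $\mathcal S$ is perfect and has trivial Schur multiplier.

\begin{proof}[Proof of Theorem \ref{thm:main2}]
For $\ell>n$ the group $A^+$ acts trivially on $A/U$, so it is a normal subgroup of $U$. Hence $\rho|_{A^+}$ is semisimple, and its constituents occur in the semisimplification of $\mathrm{Ind}_U^A\rho$. After replacing $n$ by $n^2$, we may therefore assume that $U=A$.

Apply (LP) to $\Gamma=\rho(A)$. Apply Proposition \ref{prop:simple}, with the bound $\max(c_1(n),c_2(n))$, to the maps from $\rho^{-1}(\Gamma_1)$ onto the simple factors of $\Gamma_1/\Gamma_2$. This gives $R$ such that, for large $\ell$, the kernel $\mathcal K$ of $A^+\to\mathcal S$ satisfies $\rho(\mathcal K)\subset\Gamma_2$. For $\ell>n$ the group $A^+$ preserves each eigenspace of $\Gamma_2$, so $\rho(A^+)$ centralizes $\Gamma_2$. Thus $A^+/(\mathcal K\cap\ker\rho)$ is a central extension of $\mathcal S$ by $\rho(\mathcal K)$, and so it is isomorphic to $\mathcal S\times\rho(\mathcal K)$. It is generated by $\ell$-elements, while $\rho(\mathcal K)$ has order prime to $\ell$. Hence $\rho(\mathcal K)=1$.
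\end{proof}

\section{Galois representations}
\label{s:Galois}

From now on $d=2$. Let $R$ and $H$ be as above, and let $Y\to\PP^1$ be the associated $H$-cover, with inertia groups $I_0,I_1,I_\infty$ generated by the images of the standard generators $x,y,(xy)^{-1}$ of $F$. By \cite[Theorem 4.1]{BCL}, there is a number field $K_R$ such that $G_{K_R}\subset A(R)$ and $\Rb$ is isomorphic, as a module for $H\times G_{K_R}$, to the adelic Tate module of the generalized Jacobian of $Y$. We take $K_R$ large enough that the cusps of $Y$ are rational over it. As in \cite[\S5]{BCL}, there is then an exact sequence
\begin{equation}
\label{eq:genjac}
0\to\Bigl(\bigoplus_{j=0,1,\infty}\Q_\ell(1)[H/I_j]\Bigr)\Big/\Q_\ell(1)\to\Rb\otimes\Q_\ell\to T_\ell(Y)\otimes\Q_\ell\to0,
\end{equation}
where $T_\ell(Y)$ is the Tate module of the Jacobian. The middle term is isomorphic to $\Q_\ell[H]\oplus\Q_\ell$ as an $H$-module. So $W_{V,\lambda}$ has dimension $\dim V$ if $V$ is non-trivial, and dimension $2$ if $V$ is trivial.

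By Weil's theorem, the trace on \eqref{eq:genjac} of an element of $H$ times a positive power of Frobenius is an integer independent of $\ell$. Hence Schur systems restrict to compatible systems of $G_{K_R}$. Replacing $R$ by a smaller subgroup $R'$ only restricts $W_{V,\lambda}$ to $A(R')$. There are finitely many Schur systems of a given level and dimension.

We will twice use the following fact: two homomorphisms are equal if they agree on a normal subgroup whose image has trivial centralizer in the target. We also recall that a compact subgroup of $\PGL_n(\Qb_\ell)$ has compact preimage in $\SL_n(\Qb_\ell)$, so that it is integral in a suitable basis and can be reduced.

\begin{proposition}
\label{prop:key}
Let $(\rho_\lambda)$ be a strongly irreducible compatible system of dimension $n$. Let $m\ge1$, and let $R$ be given by Theorem \ref{thm:main2} for the bound $\max(m,n^2)$.
\begin{enumerate}
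\item[i.] Let $\ell$ be large, let $\widetilde\rho:U\to\PGL_n(\Qb_\ell)$ be an extension of $\PP\rho_\lambda$ with $[A:U]\le m$, and let $r$ be a reduction of $\widetilde\rho$. Then there is a Schur system $\theta$ of level $R$ such that, on $U\cap A(R)$, $r$ is conjugate to the reduction of $\PP\theta_\lambda$.
\item[ii.] If the same $\theta$ arises in this way for infinitely many $\ell$, then condition (c) of Theorem \ref{thm:main1} holds for $\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $K\supset K_R$. An element of $\PGL_n$ that centralizes the image of an open subgroup under $\PP\rho_\lambda$ conjugates $\rho_\lambda$ to its twist by a character of order dividing $n$. It therefore commutes with $\rho_\lambda$ on a smaller open subgroup, and is trivial. So $\widetilde\rho=\PP\rho_\lambda$ on all of $G_K\cap U$, which has index at most $m$ in $G_K$.

(i) Let $\Gamma$ be the preimage of $r(U)$ in $\SL_n(\Fb_\ell)$. By strong irreducibility, for large $\ell$ all subgroups of $\Gamma$ of index at most $\max(n,c_1(n))$ are irreducible. In the notation of (LP), the stabilizer of an eigenspace of $\Gamma_2$ has index at most $n$, so $\Gamma_2$ is scalar. Since $\Gamma_1=\Gamma^+\Gamma_2$, the group $\Gamma^+$ is irreducible.

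The group $r(U)$ has no non-trivial normal $\ell$-subgroup. So the semisimplification of its conjugation action on $n\times n$ matrices is faithful. By Theorem \ref{thm:main2}, $r|_{A^+}$ factors through the group $\mathcal S$ of \eqref{eq:S}. It lifts to an irreducible linear representation of $\mathcal S$, because the Schur multiplier is trivial.

Now $\mathcal S$ is the group of $\F_\ell$-points of a form of $\prod_V\SL(\overline W_V)$, where $V$ runs over the irreducible representations of $H$ over $\Qb$ and $\overline W_V$ is the reduction of $W_{V,\lambda}$. By Steinberg's theorem \cite{Steinberg}, our representation comes from an irreducible algebraic representation of this product with $\ell$-restricted highest weight. Restricting to the subgroups $\SL_2$ of the simple roots shows that the coefficients of this weight are less than $n$. So the weight lies in a finite set independent of $\ell$. For large $\ell$ its Weyl module is irreducible \cite[II.5.6]{Jantzen}, and is the reduction of a tensor product of Schur functors. This gives $\theta$ such that, after conjugation, $r$ agrees with the reduction of $\PP\theta_\lambda$ on $A^+$. The group $r(A^+)$ is perfect and irreducible, so it has trivial centralizer. The two homomorphisms therefore agree on $U\cap A(R)$.

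(ii) Let $v$ be a prime of $K$ outside the finite exceptional sets of the two systems. The element $\mathrm{Frob}_v^{m!}$ lies in every subgroup of index at most $m$ in $G_K$. Let $(a_i)$ and $(b_i)$ be the roots in $\Qb$ of the Frobenius polynomials of $\rho$ and $\theta$ at $v$. By (i), after reordering the $b_i$, the numbers $(a_i/b_i)^{m!}$ are congruent to each other modulo primes over infinitely many $\ell$. So they are equal.

Now let $\lambda$ be arbitrary. On a small open subgroup $G'$ of $G_K$, all eigenvalues of $\rho_\lambda$ and $\theta_\lambda$ lie in the torsion-free group $1+\ell^2\overline\Z_\ell$, and $\det\rho_\lambda/\det\theta_\lambda=\chi^n$ for a character $\chi$ with values in that group. If $v\nmid\ell$ and $\mathrm{Frob}_v\in G'$, it follows that $\lambda(a_i/b_i)=\chi(\mathrm{Frob}_v)$ for all $i$. By the Chebotarev density theorem, $\rho_\lambda$ and $\chi\otimes\theta_\lambda$ have the same trace on $G'$. They are isomorphic on $G'$ because $\rho_\lambda|_{G'}$ is irreducible.
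\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
If (c) holds with $\theta$ of level $R$, then $\PP\theta_\lambda$ extends $\PP\rho_\lambda$ to $A(R)$ for every $\lambda$, which is (a). Clearly (a) implies (b). If (b) holds, then one of the finitely many Schur systems in Proposition \ref{prop:key}(i) arises for infinitely many $\ell$, and Proposition \ref{prop:key}(ii) gives (c).
\end{proof}

\section{The case of modular forms and Jacobians}
\label{s:Jacobians}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
A Schur system of dimension $2$ consists of a single $W_{V,\lambda}$ of dimension $2$. We use this in the first two parts.

(i) If the assertion fails, Theorem \ref{thm:main1} shows that the adjoint of $\rho_{f,\lambda}$ is isomorphic, on an open subgroup, to the adjoint of some $W_{V,\lambda}$. The Hodge--Tate weights of the Tate module of a semi-abelian variety lie in $\{0,1\}$, so those of the adjoint of $W_{V,\lambda}$ lie in $\{-1,0,1\}$. But the adjoint of $\rho_{f,\lambda}$ has the weight $k-1\ge2$ by \cite{FaltingsHT}.

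Before turning to (ii) and (iii), we record the effect of having coefficients in $\Z_\ell$. Suppose the extension in Proposition \ref{prop:key}(i) comes from a homomorphism to $\GL_n(\Z_\ell)$, so that $r(U)\subset\PGL_n(\F_\ell)$. Let $k_V$ be the field of definition of the reduction of $V$ at $\lambda$. By \eqref{eq:S},
\begin{equation}
\label{eq:section}
\PSL_{\dim W_{V,\lambda}}(k_V)\ \text{ is a section of }\ \PGL_n(\F_\ell)\ \text{ whenever }\mu_V\neq\emptyset.
\end{equation}

(ii) Take $R$ as in Proposition \ref{prop:key} for $n=2$, and let $h=|H|$. Suppose that $T_\ell(E)$ extends with index at most $m$ for infinitely many $\ell\equiv-1\bmod h$. One $V$ then arises for infinitely many of these primes. By \eqref{eq:section}, $k_V=\F_\ell$. So the character $\chi_V$ of $V$ satisfies $\chi_V(\gamma)=\chi_V(\gamma^\ell)=\chi_V(\gamma^{-1})$ for $\gamma\in H$, and $V$ is self-dual.

By Proposition \ref{prop:key}(ii), $W_{V,\lambda}$ is irreducible on every open subgroup of $G_{K_R}$. Since $G_{K_R}$ acts by scalars on the left term of \eqref{eq:genjac}, $V$ does not occur in that term. Hence $V$ is non-trivial, $\dim V=2$, and neither $x$ nor $y$ has the eigenvalue $1$ on $V$.

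If $V$ is orthogonal, this forces $x$ and $y$ into the abelian group $\mathrm{SO}_2$, which contradicts the irreducibility of $V$. So $V$ is symplectic. The Weil pairing is non-degenerate on the $V$-isotypic part $V\otimes W_{V,\lambda}$ of $T_\ell(Y)\otimes\Qb_\ell$. Being alternating and $H$-invariant, it is the tensor product of the symplectic form on $V$ with a symmetric form on $W_{V,\lambda}$. So $G_{K_R}$ acts on $W_{V,\lambda}$ through $\mathrm{GO}_2$, which has an abelian subgroup of index $2$. This is again a contradiction.

(iii) Let $n=2g$. Suppose $T(B)$ extends to a subgroup of some index $m'$, and take $R$ as in Proposition \ref{prop:key} for $n$ and $m'$. We choose $\ell$ as in Minkowski's bound for finite subgroups of $\GL_n(\Q)$. By Dirichlet's theorem, there are infinitely many $\ell\equiv3\bmod8$ that are primitive roots modulo $p^2$ for every odd prime $p$ dividing $|H|$. One Schur system $\theta$ arises for infinitely many of them. Fix such an $\ell$, and a $V$ with $\mu_V\ne\emptyset$.

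We have $\dim V\le n$, and $[k_V:\F_\ell]\le n^2$ by \eqref{eq:section}. So the image $L$ of $H$ in $\GL(V)$ embeds in $\GL_{n^3}(\F_\ell)$, and $|L|$ divides $\prod_{i\le n^3}(\ell^i-1)$. For a prime $p$ dividing $|H|$, the valuation $v_p(\ell^i-1)$ is at most $2+v_p(i)$, and it is zero unless $p-1$ divides $i$. Thus $|L|$ is bounded in terms of $g$ alone. This leaves finitely many possibilities for $V$ as a representation of $F$. Hence, up to change of level, $\theta$ lies in a finite set depending only on $g$.

If $B$ and $B'$ give the same $\theta$, then by Proposition \ref{prop:key}(ii) their Tate modules over $\Qb_\ell$ differ by a character on an open subgroup. This character has finite order, since the two determinants are equal. By \cite{Faltings}, $B$ and $B'$ are isogenous over $\Qb$.
\end{proof}

\begin{remark}
\label{rem:gap}
Theorem 1.1 of \cite{BCL} concerns the curve $E_\zeta: v^2=u(u-1)(u-\zeta)$, where $\zeta$ is a root of unity of odd order $t>1$. Its proof would extend every $T_\ell(E_\zeta)$ to a subgroup independent of $\ell$. By Theorem \ref{thm:examples}(ii), this is impossible when $E_\zeta$ does not have complex multiplication. That proof uses that the elliptic involution fixes every cusp of the Bely\u{\i} map $u^t$. However, the involution exchanges the two cusps over each $t$-th root of unity other than $1$ and $\zeta$.

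The conclusion drawn there for $\widehat{GT}$ remains true. An element of $\widehat{GT}$ sends each of $x$, $y$ and $(xy)^{-1}$ to a conjugate of one of its powers. So, for every Bely\u{\i} cover, the action of an open subgroup of $\widehat{GT}$ descends from the generalized Jacobian to the Jacobian.
\end{remark}

The idea of the proof just discussed does work for the following curves. They also show that one cannot drop the congruence condition in Theorem \ref{thm:examples}(ii).

\begin{example}
\label{ex:positive}
For odd $t\ge3$, let $X$ be the curve $v^t=u(u-1)/(u+1)$ of genus $t-1$, with the Bely\u{\i} map $u^2$. Let $F''\subset F'\subset F$ be the open subgroups corresponding to $X$ and to the $u$-line. The curve $X$ is totally ramified over all four cusps $0,\pm1,\infty$ of the $u$-line. So the subgroup of $(F'')^{\mathrm{ab}}$ generated by inertia injects into $(F')^{\mathrm{ab}}$ with finite cokernel. The kernel of $(F'')^{\mathrm{ab}}\to(F')^{\mathrm{ab}}$ is therefore identified with a subgroup of finite index in $T(X)$. This kernel is stable under $A(R)$ for $R\subset F''$, so $T(X)$ extends to an open subgroup of $A$.

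Modulo $2$ the cusps $1$ and $-1$ collide, and their local monodromies are inverse to each other. The cover is tame at $2$, so its stable reduction consists of two rational curves meeting in $t$ points. Hence, for odd $\ell$, an open subgroup of inertia at $2$ acts unipotently and non-trivially on each of the $t-1$ two-dimensional eigenspaces of $\Z/t$ in $T_\ell(X)\otimes\Qb_\ell$. By semisimplicity \cite{Faltings}, each eigenspace is irreducible on all open subgroups of the Galois group.

For $t=3$, the curve is $w^2=v^6+6v^3+1$. The action of $\mathfrak S_3$ generated by $\Z/3$ and $(v,w)\mapsto(1/v,w/v^3)$ shows that its Jacobian is isogenous to $E^2$ for an elliptic curve $E$, which is non-CM because of its reduction at $2$. Thus $T(E)\oplus T(E)$ extends, and the $T_\ell(E)\otimes\Q_\ell$ with $\ell\equiv1\bmod3$ extend to a common open subgroup, although $T(E)$ does not extend.
\end{example}

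\section{A construction of free pro-$\ell$ quotients of $\Aut(\widehat F_2)$}
\label{s:free}

Fix an odd prime $\ell$. Let $P$ be the free pro-$\ell$ group on $x_1,x_2$. By Gasch\"utz's lemma, $\mathcal G=\Aut(P)$ is a quotient of $A$. For $s\ge1$, let $Q_s$ be the Heisenberg group over $\Z/\ell^s$, viewed as a quotient of $P$ by means of its standard generators. Let $\Omega\subset P$ be the preimage of the set of non-trivial central elements of $Q_1$. This set is open and closed, and it is stable under $\mathcal G$ and under inversion.

Let $\mathcal X$ be the profinite space of $P$-conjugacy classes in $\Omega$. For a profinite space $Z$, we write $\mathcal C(Z)$ for the ring of continuous functions $Z\to\F_\ell$, and $\F_\ell[[Z]]$ for the dual space of measures.

\begin{lemma}
\label{lem:cocycle}
There is a continuous $1$-cocycle $j:\mathcal G\to\F_\ell[[\mathcal X]]$ with the following properties.
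\begin{enumerate}
\item[i.] It vanishes on inner automorphisms.
\item[ii.] For each $w\in\Omega$ there is a measure $b_w$ such that $j(\alpha)=(1-\alpha)b_w$ whenever $\alpha(w)=w$.
\item[iii.] There are $\mathcal G$-stable open and closed sets $\mathcal X_s\subset\mathcal X$, $s\ge1$, such that the homomorphisms $\alpha\mapsto j(\alpha)(\mathcal X_s)$ from $\mathcal G$ to $\F_\ell$ are linearly independent.
\end{enumerate}
\end{lemma}

The cocycle is a pro-$\ell$ relative of Morita's trace, and (ii) comes from an analogue of the unitarity of the Magnus representation of a mapping class group; see \cite{Morita}.

\begin{proof}
Let $Q$ be a finite quotient of $P$ lying over $Q_1$. For $g\in\GL_r(\Z_\ell[Q])$, let $\mathrm{Log}(g)$ be the $\Q_\ell$-linear combination of conjugacy classes of $Q$ whose pairing with the character of each representation $\sigma$ over $\Qb_\ell$ is $\log\det\sigma(g)$. This is a homomorphism that factors through $K_1$. It equals $\mathrm{tr}\log g$ when $g\equiv1$ modulo the radical.

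By the theorem of Oliver and Taylor \cite[Theorem 6.2]{Oliver}, $(1-\frac1\ell\Psi)\mathrm{Log}(g)$ has coefficients in $\Z_\ell$, where $\Psi$ raises each class to its $\ell$-th power. Since $Q_1$ has exponent $\ell$, no class in the image of $\Omega$ is an $\ell$-th power. So the coefficients of these classes in $\mathrm{Log}(g)$ are integral. They are divisible by $\ell$ if $g\equiv1\bmod\ell$. Reducing them modulo $\ell$ and passing to the limit over $Q$, we obtain continuous $\mathcal G$-equivariant homomorphisms
$$\mathcal L:\GL_r(\Lambda)\to\F_\ell[[\mathcal X]],\qquad\Lambda=\F_\ell[[P]].$$
They factor through $K_1(\Lambda)$ and vanish on $P\subset\Lambda^*$. They satisfy $\mathcal L(\overline g^{\,T})=\overline{\mathcal L(g)}$, where the bar is induced by inversion in $P$.

The ring $\Lambda$ is the ring of non-commuting power series in $X_i=x_i-1$. Its augmentation ideal $I$ is free on $X_1,X_2$ as a left module, and free on $\overline X_1,\overline X_2$ as a right module. Define the Fox matrix $D(\alpha)\in\GL_2(\Lambda)$ by $\alpha(X_i)=\sum_kD(\alpha)_{ik}X_k$. Then $D(\alpha\beta)=\alpha(D(\beta))D(\alpha)$, so
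$$j(\alpha)=\mathcal L(D(\alpha))+\overline{\mathcal L(D(\alpha))}$$
is a cocycle.

(i) Let $\alpha$ be conjugation by $g$, and write $g^{-1}=1+\sum_kd_kX_k$. Then $D(\alpha)=g\cdot(\delta_{ik}+X_id_k)$. The identity $[1+ab]=[1+ba]$ in $K_1$ gives $\mathcal L(D(\alpha))=2\mathcal L(g)+\mathcal L(g^{-1})=0$.

(ii) For $w\in\Omega$ we have $w-1\equiv c(X_1X_2-X_2X_1)\bmod I^3$ with $c\in\F_\ell^*$. Hence
$$w-1=\sum_{i,k}\overline X_i\,(M_w)_{ik}\,X_k$$
for a unique matrix $M_w$, and $M_w$ is invertible. If $\alpha(w)=w$, applying $\alpha$ to this equation gives
$$M_w=\overline{D(\alpha)}^{\,T}\alpha(M_w)\,D(\alpha).$$
So we can take $b_w=\mathcal L(M_w)$.

(iii) Let $\mathcal X_s$ consist of the classes in $\Omega\cap P^{\ell^s}[P,P]$. Put $z=[x_1,x_2]$, and define $\alpha_s\in\mathcal G$ by $x_1\mapsto zx_1^{\ell^s}z^{-1}x_1$ and $x_2\mapsto x_2$. The image of $D(\alpha_s)$ over $\F_\ell[Q_s]$ is $\mathrm{diag}(1+z\nu,1)$, where $\nu=\sum_{0\le i<\ell^s}x_1^i$. In $\Z_\ell[Q_s]$, the element $z$ is central and $\nu^2=\ell^s\nu$. As $\ell$ is odd, $\log(1+z\nu)\equiv z\nu\bmod\ell$. For $t\le s$, the set $\mathcal X_t$ is pulled back from $Q_s$, and it contains the class of $zx_1^i$ exactly when $\ell^t$ divides $i$. Hence $j(\alpha_s)(\mathcal X_t)=2\ell^{s-t}$ in $\F_\ell$. This is zero for $t<s$ and non-zero for $t=s$, which proves the independence.
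\end{proof}

\begin{lemma}
\label{lem:acyclic}
Let a profinite group $G$ act freely on a profinite space $Z$. Let $M$ be a discrete $G$-module with a compatible structure of $\mathcal C(Z)$-module. Then $H^q(G,M)=0$ for $q>0$.
\end{lemma}

\begin{proof}
The map $Z\to G\backslash Z$ has a continuous section \cite[Lemma 5.6.5]{RZ}. So there is an equivariant map $Z\to G$, which makes $M$ a $\mathcal C(G)$-module. If $G'$ is open and normal, the idempotents of $\mathcal C(G/G')$ show that $M^{G'}$ is an induced $G/G'$-module. Now pass to the limit over $G'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Define closed normal subgroups of $\mathcal G$ by $N_0=\mathcal G$ and
$$N_{i+1}=\{\alpha\in N_i:\ j(\alpha)\text{ maps to $0$ in }\F_\ell[[N_i\backslash\mathcal X]]\}.$$
Each $N_i/N_{i+1}$ embeds in $\F_\ell[[N_i\backslash\mathcal X]]$. So if $N=\bigcap N_i$, then $G=\mathcal G/N$ is a countably based pro-$\ell$ group. By Lemma \ref{lem:cocycle}(iii), $H^1(G,\F_\ell)$ is infinite. It remains to show that $H^2(G,\F_\ell)=0$, since this implies that $G$ is free.

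Let $\mathcal Y=N\backslash\mathcal X=\varprojlim N_i\backslash\mathcal X$ and $\mathcal E=\F_\ell[[\mathcal Y]]$. The cocycle $j$ induces a cocycle $G\to\mathcal E$, and hence an affine action $g\cdot a=ga+j(g)$ of $G$ on $\mathcal E$. If the image of $j(\alpha)$ in $\mathcal E$ has the form $(1-\alpha)a$, then induction on $i$ shows that $\alpha\in N_i$ for all $i$. This has two consequences. First, the affine action of $G$ on $\mathcal E$ is free. Second, by parts (i) and (ii) of Lemma \ref{lem:cocycle}, $N$ contains the stabilizer of every point of $\mathcal X$, so that $G$ acts freely on $\mathcal Y$.

For a finite subgroup $G_0$ of $G$, the module $\mathcal E$ is therefore induced. So $H^1(G_0,\mathcal E)=0$, and $G_0$ has a fixed point under the affine action. Thus $G$ is torsion free. It follows that $G$ acts freely on $\mathcal Y^k/\mathfrak S_k$ for all $k\ge1$, because the stabilizers there are finite.

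Every element of $\mathcal C(\mathcal E)$ is a polynomial in continuous linear forms, and the space of these forms is $\mathcal C(\mathcal Y)$. Let $\mathcal P_k\subset\mathcal C(\mathcal E)$ be the space of polynomial functions of degree at most $k$. It is stable under the affine action, and $\mathcal P_0=\F_\ell$. As a $G$-module, $\mathcal P_k/\mathcal P_{k-1}$ is the quotient of $\mathrm{Sym}^k\mathcal C(\mathcal Y)$ by the span of the multiples of $\ell$-th powers of linear forms.

We claim that this quotient is a module over $\mathcal C(\mathcal Y^k/\mathfrak S_k)$. The symmetric power is one, being the space of $\mathfrak S_k$-coinvariants of $\mathcal C(\mathcal Y^k)$. Let $e_1,\dots,e_r$ be the characteristic functions of a partition of $\mathcal Y$ into open and closed sets. A symmetric function on $\mathcal Y^k$ that is constant on the resulting boxes multiplies each monomial in the $e_i$ by a scalar. So it preserves the span of the monomials divisible by some $e_i^\ell$. Since $(\sum a_ie_i)^\ell=\sum a_ie_i^\ell$, the claim follows by taking the limit over all partitions.

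Lemma \ref{lem:acyclic} now gives $H^1(G,\mathcal P_k/\mathcal P_{k-1})=0$ for $k\ge1$, and hence $H^1(G,\mathcal C(\mathcal E)/\F_\ell)=0$. Applied to $Z=\mathcal E$, it gives $H^2(G,\mathcal C(\mathcal E))=0$. The exact sequence
$$H^1(G,\mathcal C(\mathcal E)/\F_\ell)\to H^2(G,\F_\ell)\to H^2(G,\mathcal C(\mathcal E))$$
shows that $H^2(G,\F_\ell)=0$.
\end{proof}

\end{document}
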